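\documentclass{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{rmk}[defn]{Remark}
\newtheorem{qn}[defn]{Question}
\theoremstyle{plain}
\newtheorem{thm}[defn]{Theorem}
\newtheorem{cor}[defn]{Corollary}
\newtheorem*{partB}{Theorem~\ref{MainThm} (part B)}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}

\begin{document}

\title[Multitwists and singular fibers]{Multitwists and singular fibers\\
of symplectic Lefschetz fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider Lefschetz fibrations over the $2$--sphere in which one
fiber may contain many critical points. We prove that a nontrivial,
relatively minimal fibration of genus at least two has at least five
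singular fibers. For holomorphic fibrations this was conjectured by
Beauville and proved by Tan from the Miyaoka--Yau inequality. Our proof
uses only the topology of surfaces, so it covers all symplectic
Lefschetz fibrations. More generally, on any surface with marked points
we describe all the ways of writing the identity as a product of at
most four positive multitwists, and we show that each of them is the
monodromy of a holomorphic family of curves.
\end{abstract}

\subjclass[2020]{57K43; 57K20, 14D06}

\maketitle

\section{Main Results}

Surfaces and $4$--manifolds are oriented throughout, and homeomorphisms
preserve orientation. A {\em Lefschetz fibration} of genus $g$ is a
smooth map $X \to S^2$ from a closed $4$--manifold, whose regular fibers
are connected surfaces of genus $g$, and which has the form
$(z,w) \mapsto zw$ in oriented complex charts near each critical point.
{\em Several critical points may lie in the same fiber.} The fibration
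is {\em nontrivial} if it has a critical point, and {\em relatively
minimal} if no fiber contains a sphere of square $-1$. When $g \geq 2$,
the total space carries a symplectic form with symplectic
fibers~\cite{GS}, but it need not carry any complex structure~\cite{OS}.

The holomorphic, relatively minimal examples are the semistable
families of curves over $\CP^1$, and Szpiro asked how few singular
fibers a nontrivial family can have. Beauville~\cite{B1} showed that
four are necessary when $g \geq 1$ and conjectured that five are
necessary when $g \geq 2$. Tan~\cite{Tan} proved the conjecture using
the Miyaoka--Yau inequality (see also~\cite{Viet}).

On the symplectic side, the clustering of critical points in fibers has
been studied by Amor\'os, Bogomolov, Katzarkov and
Pantev~\cite{ABKP,BKP} and by Braungardt and Kotschick~\cite{BK}, who
bound the number of critical points from above in terms of the number
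of singular fibers. There are also lower bounds, linear in $g$, for the
number of critical points; see for instance~\cite{Li}. These lower
bounds do not count fibers, since even a stable fiber can have $3g-3$
nodes. As far as we know, the symplectic version of Beauville's
conjecture has remained open.

Our theorem has two parts. Part~A settles that version of the
conjecture. It is a consequence of part~B, which describes everything
that can happen with four or fewer singular fibers, in any genus and
with any number of sections.

\begin{thm}[part A] \label{MainThm}
A nontrivial, relatively minimal Lefschetz fibration of genus
$g \geq 2$ over $S^2$ has at least five singular fibers.
\end{thm}

To state part~B, let $S$ be a closed connected surface and let
$P \subset S$ be a finite set of {\em marked points} with
$\chi(S \setminus P) < 0$. Let $\M(S,P)$ be the group of isotopy classes
of homeomorphisms of $S$ fixing $P$ pointwise. A simple closed curve in
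$S \setminus P$ is {\em essential} if it bounds no disk containing at
most one marked point. A {\em multicurve} $A$ is a finite disjoint union
of essential curves; parallel components are allowed. The {\em positive
multitwist} $T_A$ is the product of the right-handed Dehn twists about
the components of $A$.

A relation $T_{A_1} \cdots T_{A_s} = 1$ is {\em holomorphic} if there is
a holomorphic family of stable pointed curves over $\CP^1$ with $s$
singular fibers whose monodromies are $T_{A_1}, \ldots, T_{A_s}$, for
some standard system of loops and some identification of a smooth fiber
with $(S,P)$. A {\em flat structure} is a Euclidean cone structure with
transition maps $z \mapsto \pm z + c$.

\begin{partB}
Suppose that $T_{A_1} \cdots T_{A_s} = 1$ in $\M(S,P)$, where
$1 \leq s \leq 4$ and each $A_i$ is a nonempty multicurve. Then one of
the following holds.
\begin{enumerate}
\item $s=3$, $S$ is a sphere, $|P|=4$, and the relation is the lantern
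relation.
\item $s=4$, $S$ is a sphere, $|P|=5$, each $A_i$ is a single curve, and
the relation is the product of two lantern relations
\[ T_{A_1}T_{A_2} = T_c^{-1}T_d, \qquad T_{A_3}T_{A_4} = T_d^{-1}T_c. \]
\item $s=4$ and the four multitwists are affine for a single flat
structure on $S$. Either $S$ is a torus with no cone points, or $S$ is a
sphere with exactly four cone points, each marked and of angle $\pi$.
The derivatives generate a lattice in $\PSL_2(\R)$ which uniformizes a
four-punctured sphere.
\end{enumerate}
In every case the relation is holomorphic.
\end{partB}

To deduce part~A, recall that the vanishing cycles of one singular fiber
are disjoint. If one of them bounded a disk, an innermost such cycle
would give a sphere of square $-1$ in that fiber. So a relatively
minimal fibration with $s$ singular fibers gives a relation among $s$
nontrivial positive multitwists with $P = \emptyset$, and part~B shows
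that $s \leq 4$ is impossible when $g \geq 2$.

The main tool is Thurston's construction~\cite{Thurston} of a flat
structure in which two multitwists are affine, in the form given by
Leininger~\cite{Leininger}. The key observation is that, when $T_AT_B$
is pseudo-Anosov, it fixes each singular point and turns the prongs there
one step clockwise. If its inverse is also a product of two positive
multitwists, then it must also turn them one step counterclockwise, so
there are at most two prongs. Angles in the universal cover of
$\SL_2(\R)$ were used in a similar spirit for genus one fibrations
in~\cite{ABKP}. The reducible case is related to the characterizations
of the lantern relation by Hamidi-Tehrani~\cite{HT} and
Margalit~\cite{Margalit}. The relation in case~(2) is known; it is one
of the daisy relations of~\cite{EMV}.

\section{Applications}

We collect some consequences here and postpone the proof of part~B to
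sections~\ref{S:Proof} and~\ref{S:Hol}.

Let $s(g)$ be the least number of singular fibers of a nontrivial,
relatively minimal Lefschetz fibration of genus $g$ over $S^2$.

\begin{cor}
We have $s(2) = s(3) = 5$, and $s(g) \in \{5,6\}$ for all $g \geq 2$.
\end{cor}

\begin{proof}
The lower bound is part~A. Semistable families with five singular fibers
were constructed by Tan~\cite{Tan} in genus two and by
Beauville~\cite{B1} in genus three. Beauville also constructed families
with six singular fibers in every genus $g \geq 2$.
\end{proof}

\begin{rmk}
Applied to holomorphic fibrations, part~A gives a proof of Tan's theorem
which uses neither Hodge theory nor the Miyaoka--Yau inequality.
\end{rmk}

Beauville~\cite{B2} showed that there are exactly six semistable
families of elliptic curves over $\CP^1$ with four singular fibers.
Their total spaces are rational elliptic surfaces. The mapping class
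group of the torus is unchanged by marking one point, so part~B also
shows that a relatively minimal genus one Lefschetz fibration with four
singular fibers has the monodromy of one of these six families.

The monodromy of a Lefschetz pencil is a factorization of the boundary
multitwist on a surface with boundary. For such factorizations we obtain
the following.

\begin{cor} \label{C:Boundary}
Let $F$ be a compact connected surface of genus $g$ with $n \geq 1$
boundary components and $\chi(F)<0$. Suppose that some product of
boundary twists equals a product of $s$ nontrivial positive multitwists,
$1 \leq s \leq 4$, about curves that are neither null-homotopic nor
boundary parallel. Then either $g=0$ and $n \leq 6$, or $g=1$ and
$n \leq 9$.
\end{cor}

\begin{proof}
Collapse each boundary circle to a marked point and apply part~B. Only
case~(3) needs an argument.

Suppose that $S$ is a torus, and take one marked point as the origin.
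The monodromy group has finite index in $\SL_2(\Z)$ and fixes every
marked point. Hence the marked points are torsion points, and they
define distinct torsion sections of one of Beauville's six surfaces.
These surfaces have at most nine torsion sections~\cite{MP}.

Suppose that $S$ is a sphere, and write it as $(\R^2/\Z^2)/\pm 1$. The
affine maps fixing the four cone points form the group
$\Gamma(2)/\pm 1$, which uniformizes the three-punctured sphere. By
comparison of areas, the monodromy group has index two in it. The
corresponding double cover is ramified over exactly two of the three
cusps, so after a change of basis the monodromy group contains
\[ (x,y) \mapsto (x,y+2x) \qquad \text{and} \qquad
   (x,y) \mapsto (x+4y,y). \]
A point fixed up to sign by both maps has $2x \in \Z$ and $4y \in \Z$.
There are six such points in $S$.
\end{proof}

The Hesse pencil of plane cubics, with its nine base points and four
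triangles, realizes $(g,n) = (1,9)$.

Our argument treats the singular fibers two at a time, and it does not
decide between five and six in higher genus. Holomorphic fibrations with
five or six singular fibers are studied in~\cite{TTZ}.

\begin{qn}
Is $s(g) = 6$ for all large $g$? Is there a relation among five positive
multitwists that is not holomorphic?
\end{qn}

\section{The main proof} \label{S:Proof}

We first state what we need from Nielsen--Thurston theory; see
\cite{BLM,FM,FLP}. If $R \subset S$ is a connected subsurface with
essential boundary, let $\hat R$ be the closed surface obtained by
collapsing each boundary circle to a point. These points, together with
those of $P \cap R$, are the {\em punctures} of $\hat R$.

Let $\phi \in \M(S,P)$, and let $\C$ be a $\phi$--invariant set of
distinct isotopy classes of disjoint essential curves. The components of
$S$ cut along $\C$ are the {\em pieces}. We call $\C$ {\em adequate} if
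some power $\phi^N$, $N>0$, preserves each piece $R$ and induces on
$\hat R$, relative to the punctures, either the identity or a
pseudo-Anosov class.

\begin{itemize}
\item[(NT1)] Each curve $c$ of an adequate system has a {\em twist
number} $\tau_\phi(c) \in \mathbb{Q}$, which depends only on $\phi$ and
$c$ and satisfies $\tau_{\phi^{-1}}(c) = -\tau_\phi(c)$. To compute it,
represent a power $\phi^N$ by a map which preserves an annulus around
$c$, and which on each adjacent piece is the identity or a pseudo-Anosov
map fixing all prongs. An arc crossing the annulus between two fixed
points is wound some number $m$ of times to the right, and
$\tau_\phi(c) = m/N$. This is the screw number of~\cite{MM}, or the sum
of the fractional Dehn twist coefficients~\cite{HKM} on the two sides.
It is an invariant because it can be read from the action on the ideal
boundary of the annular cover associated to $c$.

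\item[(NT2)] There is at most one adequate system on which $\tau_\phi$
is nowhere zero. Indeed every adequate system contains the canonical
reduction system of~\cite{BLM}. Any additional curve lies inside a
subsurface on which a power of $\phi$ is the identity, and so has twist
number zero.

\item[(NT3)] On a punctured surface of negative Euler characteristic,
two isotopic homeomorphisms that are both periodic, or both
pseudo-Anosov, are conjugate by a homeomorphism isotopic to the
identity. In the pseudo-Anosov case the conjugacy matches the invariant
measured foliations up to scale.
\end{itemize}

We say that a periodic homeomorphism of a closed surface is {\em
clockwise} if it has a fixed point and if, near every fixed point, it is
conjugate to a clockwise rotation through strictly between zero and half
a turn. This property is invariant under conjugation, and a map and its
inverse cannot both have it.

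\begin{proof}[Proof of theorem~\ref{MainThm}, part B]
There are three steps. Step~1 finds the Nielsen--Thurston form of a
product of two positive multitwists. Step~2 compares the forms of
$T_{A_1}T_{A_2}$ and $T_{A_3}T_{A_4}$ and deals with the pseudo-Anosov
case. Step~3 deals with the remaining cases. The assertions about the
lattice and about holomorphic families, which are not needed for part~A,
are proved in section~\ref{S:Hol}.

\medskip
\noindent{\bf Step 1}\quad
Let $A$ and $B$ be multicurves, possibly empty, in minimal position in
$S \setminus P$, and let $\phi = T_AT_B$. A connected component of
$A \cup B$ is either an {\em isolated} curve or a graph $\Gamma$ with at
least one crossing. For each such $\Gamma$, take a regular neighborhood
and add those complementary components that are disks with at most one
marked point. Call the result $R$ the {\em support} of $\Gamma$. The
added disks contain no essential curves, so the supports are disjoint
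from each other and from the isolated curves. Each support has essential
boundary, and $\chi(R \setminus P) < 0$ because $R$ contains curves that
intersect essentially.

Let $\C^+$ be the set of isotopy classes of isolated curves and of
boundary circles of supports. Each of these has a representative
disjoint from $A \cup B$, so
\begin{equation} \label{E:Sides}
\text{$\phi$ preserves each curve of $\C^+$ and each of its two sides.}
\end{equation}

\smallskip
\noindent{\em The flat structure on a support.}
Fix $\Gamma$ and $R$. Form the connected bipartite graph with a vertex
for each curve in $\Gamma$ and an edge for each crossing. Let $t>0$ be
its spectral radius and let $(x_c)$ be a positive eigenvector. The cell
decomposition of $\hat R$ dual to $\Gamma$ has one quadrilateral for
each crossing. If the crossing is between $c \subset A$ and
$c' \subset B$, make this a rectangle of height $x_c$ and width
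$x_{c'}$, in which $c$ is horizontal. This defines a flat structure on
$\hat R$.

There is one vertex $v$ in each region of $\hat R \setminus \Gamma$, and
we place it at the puncture if the region has one. If the region has
$2k_v$ sides, then the cone angle at $v$ is $k_v\pi$. By minimal
position, a vertex with $k_v=1$ is a puncture.

The rectangles along a curve $c$ form a cylinder whose two boundary
circles are at distance $x_c$ and have length $tx_c$. Hence $T_A$ and
$T_B$ are represented on $\hat R$ by affine maps $a$ and $b$ with
derivatives
\begin{equation} \label{E:Matrices}
\alpha = \begin{pmatrix} 1 & t \\ 0 & 1 \end{pmatrix}, \qquad
\beta = \begin{pmatrix} 1 & 0 \\ -t & 1 \end{pmatrix}.
\end{equation}
The map $a$ fixes every horizontal edge pointwise, and $b$ fixes every
vertical edge pointwise. Put $f = ab$. It fixes every vertex, and its
derivative $\alpha\beta$ has trace $2-t^2$. We call $R$ {\em elliptic},
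{\em parabolic} or {\em hyperbolic} according as $t<2$, $t=2$ or $t>2$.

\smallskip
\noindent{\em The rotation at a vertex.}
Measure directions by the counterclockwise angle from the horizontal.
Let $\tilde\alpha, \tilde\beta \colon \R \to \R$ be the lifts, having
fixed points, of the actions of $\alpha$ and $\beta$ on directions. They
commute with translation by $\pi$. The map $\tilde\alpha$ fixes $\pi\Z$,
the map $\tilde\beta$ fixes $\frac{\pi}{2} + \pi\Z$, and each moves every
other point down by less than $\pi$. Therefore
\begin{equation} \label{E:Displacement}
-2\pi < \tilde\alpha\tilde\beta(u) - u < 0 \qquad
\text{for all } u \in \R.
\end{equation}
Let $-\theta$ be the translation number of $\tilde\alpha\tilde\beta$.

If $t \geq 2$, then the eigenvalues of $\alpha\beta$ are negative, so
each eigendirection moves by an odd multiple of $\pi$. By
\eqref{E:Displacement} it moves by exactly $-\pi$, and $\theta = \pi$.
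If $t<2$, then $\alpha\beta$ is conjugate in $\SL_2(\R)$ to the
clockwise rotation through $\theta$, and $2\cos\theta = 2-t^2$. Since
$\theta$ is nonnegative, continuous in $t$, and tends to $0$ with $t$,
we have $0 < \theta < \pi$.

The circle of directions at a vertex $v$ is $\R/k_v\pi\Z$. Because $a$
fixes all the horizontal directions at $v$ and $b$ fixes all the
vertical ones, they act on this circle by $\tilde\alpha$ and
$\tilde\beta$. An eigenline determines $k_v$ rays at $v$, spaced at
angle $\pi$. This gives the key fact:
\begin{equation} \label{E:Key}
\parbox{0.8\textwidth}{If $t \geq 2$, then at every vertex $f$ sends
each ray along a given eigenline to the next such ray in the clockwise
order.}
\end{equation}

\smallskip
\noindent{\em The three types of support.}
If $R$ is hyperbolic, then $f$ is pseudo-Anosov relative to the
punctures, and all its singular points are vertices.

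If $R$ is elliptic, then $f$ is an isometry after a linear change of the
flat structure. It fixes a vertex, so it is periodic. A graph containing
a cycle or a double edge has spectral radius at least $2$, so the
bipartite graph is a tree. We can therefore orient the curves of
$\Gamma$ so that all crossings have the same sign, and then the
transition maps of the flat structure are translations. In particular
each $k_v$ is even. At a vertex $v$, the map $f$ rotates clockwise
through $\theta/(k_v\pi) < \frac12$ of a turn. At any other fixed point
its derivative is $\alpha\beta$, so it rotates clockwise through
$\theta/(2\pi) < \frac12$ of a turn. Thus $f$ is clockwise.

If $R$ is parabolic, then the eigenline is spanned by $(1,1)$. Call a
vertex {\em special} if it is a puncture or has $k_v \neq 2$. There is
at least one, since $\chi(R \setminus P)<0$. Some power $f^N$ fixes
pointwise every ray leaving a special vertex along the eigenline. Each
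such ray reaches a special vertex, for otherwise its closure would
contain an open set on which $f^N$ is the identity
(compare~\cite{Veech}). These rays form a finite $f$--invariant graph
$G$, whose vertices are the special vertices and whose complement is a
union of open cylinders. Since
\[ (\alpha\beta)^2(x,y) = (x,y) + 4(x-y)(1,1) \]
is a shear turning directions counterclockwise, $f^N$ is a nonzero power
of the {\em left-handed} twist on each cylinder.

Cutting $R$ along the cores of these cylinders leaves one subsurface $Q$
for each component $G_Q$ of $G$. We call these {\em graph pieces}. A
vertex of $G_Q$ contributes $-k_v/2$ to $\chi(Q \setminus P)$ if it is a
puncture, and contributes $1-k_v/2$, with $k_v \geq 3$, if it is not. So
$\chi(Q \setminus P)<0$. It follows that the cores are essential, are
pairwise nonisotopic, and are not parallel to $\partial R$. Let $\C^-$
be the set of all these cores, over all parabolic supports.

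\smallskip
\noindent{\em Twist numbers.}
We have shown that $\C = \C^+ \sqcup \C^-$ is adequate for $\phi$. Its
pieces are the hyperbolic supports, the elliptic supports, the graph
pieces, and the {\em outer} pieces, which lie outside all supports and
on which $\phi$ is the identity. We have also shown that $\tau_\phi<0$
on $\C^-$.

To compute $\tau_\phi$ on $\C^+$, recover each support $R$ from $\hat R$
by replacing each collapsed boundary point $v$ by its circle of
directions. The twist $T_A$ is represented by $a$, extended over a
collar outside $R$ by an isotopy to the identity that keeps the
horizontal directions fixed. The same holds for $T_B$ and the vertical
directions. So, measured by translation numbers, $\phi$ turns the
boundary circle at $v$ clockwise through $\theta/(k_v\pi)$ of a turn
relative to the other end of the collar. This is a turn to the right.
Hence, for $c \in \C^+$,
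\begin{equation} \label{E:Twist}
\tau_\phi(c) = m_c + \sum_v \frac{\theta}{k_v\pi} > 0.
\end{equation}
Here $m_c$ is the number of isolated curves isotopic to $c$, the sum is
over the boundary circles of supports that are isotopic to $c$, and in
each term $\theta$ is the angle belonging to that support. (For example,
the boundary circles in the lantern relation have $\theta=\pi$ and
$k_v=1$. For two curves meeting once we have $\theta = \pi/3$ and
$k_v=2$, which gives the familiar $1/6$.)

By (NT2), the system $\C$ depends only on $\phi$, and $\C^+$ and $\C^-$
are the subsets on which $\tau_\phi$ is positive and negative.

\medskip
\noindent{\bf Step 2}\quad
Return to the given relation, and let $A_i$ be empty for
$s < i \leq 4$. Put
\[ \phi = T_{A_1}T_{A_2}, \qquad \text{so that} \qquad
   \phi^{-1} = T_{A_3}T_{A_4}. \]
Apply Step~1 to both products. They give the same system $\C$, with the
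roles of $\C^+$ and $\C^-$ exchanged. We call a curve of $\C$ positive or
negative according to the sign of $\tau_\phi$. By \eqref{E:Sides},
applied to both products, $\phi$ preserves every curve of $\C$ and each
of its sides. So it preserves every piece. Moreover:
\begin{equation} \label{E:Pieces}
\parbox{0.8\textwidth}{A piece with a negative boundary circle is a
graph piece for $\phi$, and a piece with a positive boundary circle is a
graph piece for $\phi^{-1}$.}
\end{equation}

Suppose that $\phi$ is pseudo-Anosov on some piece. Graph pieces are
periodic, so by \eqref{E:Pieces} this piece has no boundary. Thus $S$
itself is a hyperbolic support for both pairs, and $s=4$. Let $f$ and
$f'$ be the affine representatives of $\phi$ and $\phi^{-1}$ in the two
flat structures. By (NT3) we may isotope the second structure so that
$f' = f^{-1}$. The two structures then have the same invariant measured
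foliations up to scale, so they differ by a linear map of positive
determinant. In particular all four multitwists are affine for the first
structure.

Let $v$ be a cone point of angle $k\pi$ with $k \geq 3$. It is a vertex
of both structures. By \eqref{E:Key}, both $f$ and $f^{-1}$ move the $k$
unstable prongs of $f$ at $v$ one step clockwise. Then $k$ divides $2$,
which is a contradiction. So $k_v \leq 2$ at every vertex. The
Gauss--Bonnet formula $\sum_v (k_v-2) = 4g-4$, where $g$ is the genus of
$S$, now leaves two possibilities. Either $g=1$ and there are no cone
points, or $g=0$ and there are exactly four, each of angle $\pi$ and
therefore marked. This is case~(3).

\medskip
\noindent{\bf Step 3}\quad
From now on $\phi$ is periodic on every piece. We claim that a graph
piece $Q$ for $\phi$ has exactly one negative boundary circle, and that
one of the following holds:
\begin{itemize}
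\item $\hat Q$ is a sphere with three punctures, on which $\phi$ is the
identity;
\item $\phi$ is represented on $\hat Q$ by a clockwise map.
\end{itemize}

The negative boundary circles of $Q$ correspond to the faces of the
ribbon graph $G_Q$. By Step~2, the map $f$ preserves each face. By
\eqref{E:Key}, it permutes the corners at each vertex transitively. So
all the corners at a vertex belong to one face. As $G_Q$ is connected,
it has only one face. Thus $\hat Q$ is obtained from $G_Q$ by attaching
a single polygon. A periodic representative of $\phi$ on $\hat Q$ is
obtained by extending $f|_{G_Q}$ as a rotation of this polygon.

The half-edges at a vertex $v$ are also permuted transitively, and all
vertices are fixed. So all edges leaving $v$ end at the same vertex, and
$G_Q$ has either two vertices or one. Put $k=k_v$. Recall that, when we
go counterclockwise around the polygon, we leave each vertex along the
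half-edge that is next in the clockwise order after the one by which we
arrived.

Suppose that there are two vertices. They are joined by $k$ edges $e_j$,
$j \in \Z/k$, where $e_{j+1} = f(e_j)$ follows $e_j$ clockwise at both
ends. Since $\chi(\hat Q) = 3-k$ is even, $k$ is odd. If $k=1$, then both
vertices are punctures and we have the first alternative. Suppose that
$k \geq 3$. Number the sides of the polygon counterclockwise by
$i \in \Z/2k$. Side $i$ runs along $e_i$, in a direction determined by
the parity of $i$. So $f$ takes side $i$ to side $i+k+1$, and it rotates
the polygon counterclockwise through $\frac12 + \frac{1}{2k}$ of a turn.

Suppose that there is one vertex, with half-edges $h_j$, $j \in \Z/k$,
where $h_{j+1} = f(h_j)$. The pairing of half-edges into edges commutes
with $f$, so it pairs $h_j$ with $h_{j+k/2}$. Since
$\chi(\hat Q) = 2-k/2$ is even, $k$ is divisible by $4$. Side $i$ of the
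polygon, $i \in \Z/k$, leaves the vertex along $h_{i(k/2+1)}$. Since
$(k/2+1)^2 \equiv 1 \pmod k$, the map $f$ takes side $i$ to side
$i+k/2+1$. So it rotates the polygon counterclockwise through
$\frac12 + \frac1k$ of a turn.

In both cases with $k \geq 3$, the rotation of the polygon is a clockwise
rotation through strictly between zero and half a turn. At each vertex
the rotation is clockwise through $1/k < \frac12$ of a turn. No edge is
preserved, so there are no other fixed points. This proves the claim.

Together with Step~1, the claim shows that on every piece $\phi$ is
either the identity or clockwise. By symmetry the same is true of
$\phi^{-1}$. By (NT3) they cannot both be clockwise on one piece.
Therefore $\phi$ is the identity on every piece, and all the supports of
both pairs are parabolic. Since $A_1$ is nonempty, it follows that $\C$
is nonempty. By \eqref{E:Pieces} and the claim, applied to $\phi$ and to
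$\phi^{-1}$, we conclude:
\begin{equation} \label{E:Pants}
\parbox{0.8\textwidth}{For every piece $Q$, the surface $\hat Q$ is a
sphere with three punctures, and $Q$ has at most one negative and at
most one positive boundary circle.}
\end{equation}
In particular every piece contains a marked point. If $P$ is empty this
is already a contradiction, and the proof of part~A is complete.

For general $P$, let $R$ be a support for $\phi$. It is a connected union
of graph pieces glued along negative curves, and each of these pieces has
one negative boundary circle. So $R$ consists of two pieces, and $\hat R$
is a sphere with four punctures. The curves of $A_1$ in $R$ are then $m$
parallel copies of one curve, and those of $A_2$ are $n$ parallel copies
of another. These two curves meet in $i \geq 2$ points, and
$4 = t^2 = mni^2$. Hence $m=n=1$ and $i=2$.

By the lantern relation, the product of these two twists is $T_c^{-1}$
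times the twists about the boundary circles of $R$, where $c$ is the
negative curve in $R$. Thus $\tau_\phi = -1$ on every negative curve,
and by symmetry $\tau_\phi = 1$ on every positive curve. Every term of
the sum in \eqref{E:Twist} now equals $1$, so a positive curve cannot
have graph pieces for $\phi$ on both sides. Likewise a negative curve
cannot have graph pieces for $\phi^{-1}$ on both sides. By
\eqref{E:Pieces} and \eqref{E:Pants}, every curve of $\C$ therefore
bounds, on at least one side, a piece which is a disk with two marked
points. Each piece has at most two boundary circles, so $S$ is a sphere
and $\C$ consists of one curve or of two curves of opposite signs.

Suppose that $\C = \{c\}$, so that $|P|=4$. If $c$ were positive, then
$A_3$ and $A_4$ would be nonempty. Then $s=4$, and $A_1 \cup A_2$ would
consist of at least two isolated copies of $c$, contradicting
$\tau_\phi(c)=1$. So $c$ is negative. Then $A_1$ and $A_2$ are single
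curves with $T_{A_1}T_{A_2} = T_c^{-1}$, and $A_3 \cup A_4$ is one copy
of $c$. This is case~(1).

Suppose that $\C = \{c,d\}$, with $c$ negative and $d$ positive, so that
$|P|=5$. Each of the two pairs has exactly one support, and by
\eqref{E:Twist} neither has an isolated curve. This is case~(2).
\end{proof}

\section{Holomorphic models} \label{S:Hol}

\begin{proof}[End of the proof of theorem~\ref{MainThm}, part B]
Whether a relation is holomorphic is unaffected by Hurwitz moves, which
change the system of loops. It is also unaffected by conjugation by a
homeomorphism preserving $P$ as a set.

Essential curves on a four-punctured sphere correspond to slopes in
$\mathbb{Q} \cup \{\infty\}$, and lantern relations correspond to
triangles of the Farey tessellation, with a cyclic order determined by
the orientation. All such triangles are equivalent. So the relation in
case~(1) is the monodromy of the family $(\CP^1;0,1,\infty,z)$,
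$z \in \CP^1$.

In case~(2), the pair $(c,d)$ is unique up to homeomorphism. In the
support of $A_1 \cup A_2$, the possible pairs $(A_1,A_2)$ correspond to
the Farey triangles having $c$ as a vertex. A Hurwitz move on the pair
passes from one such triangle to the next. The same holds for
$(A_3,A_4)$ and $d$. So all relations in case~(2) are equivalent. Now
fix $\lambda \neq 0,1,\infty$ and consider the family
$(\CP^1;0,1,\lambda,\infty,z)$. It has four singular fibers. The first
two vanishing cycles can be chosen in a disk containing only three of
the marked points, so the product of their twists is not pseudo-Anosov.
By Step~3 this family belongs to case~(2), and it provides the required
model.

In case~(3), let $D_i \in \PSL_2(\R)$ be the derivative of $T_{A_i}$, so
that $D_1D_2D_3D_4=1$. By Step~2, each of the pairs $(D_1,D_2)$ and
$(D_3,D_4)$ is conjugate in $\PSL_2(\R)$ to the pair
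\eqref{E:Matrices} with $t>2$. The two values of $t$ agree, because
$D_1D_2$ and $D_3D_4$ are inverse to each other.

The pair \eqref{E:Matrices} freely generates a Fuchsian group. Its
convex core is a pair of pants with two cusps, corresponding to $\alpha$
and $\beta$, and one geodesic boundary circle, corresponding to
$\alpha\beta$. Since our two pairs are conjugate, the convex hulls of
their limit sets lie on the same side of the oriented axes of $D_1D_2$
and $D_3D_4$, respectively. These are one geodesic with its two
orientations, so the hulls lie on opposite sides of it. The two pairs of
pants therefore glue to a complete hyperbolic four-punctured sphere,
whose holonomy sends a standard system of loops to $D_1, \ldots, D_4$.
This proves the assertion about the lattice. It also shows that the
group $H$ generated by the four multitwists maps isomorphically onto
that lattice.

The flat structure determines a holomorphically embedded Teichm\"uller
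disk, which $H$ preserves and on which it acts through its
derivatives~\cite{Thurston,Veech}. Restrict the universal pointed curve
to this disk and divide by $H$. The result is a holomorphic family over
a four-punctured $\CP^1$ with monodromies $T_{A_1}, \ldots, T_{A_4}$.
Since these are multitwists, the family extends over the punctures as a
family of stable pointed curves, with no base change~\cite{DM,Knudsen}.
The four loops are positively oriented, because the monodromy of a
holomorphic degeneration along a positive loop is right-handed. Hence
the relation is holomorphic.
\end{proof}

\end{document}
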